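\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\PRAM}{\ensuremath{\mathsf{PRAM}}}
\newcommand{\MPC}{\ensuremath{\mathsf{MPC}}}
\newcommand{\Unif}{\mathsf{Unif}}
\newcommand{\Plant}{\mathsf{Plant}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Conn}{$D$-\textsc{Connectivity}}

\title{Tight Lower Bounds for Work-Efficient\\ Parallel $s$--$t$ Connectivity and Reachability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A path of length $D$ between two vertices can be found in $O(D)$ parallel steps by breadth-first search, or in $O(\log D)$ steps by repeated squaring, which needs polynomially more processors. For undirected graphs, Behnezhad et al.\ [FOCS 2019] nearly combined the two: their algorithm takes $O(\log D+\log\log n)$ rounds with linear resources. Known lower bounds stop at $\log D$. They account neither for the $\log\log n$ term nor for the lack of similar algorithms for directed graphs and for distances.

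We prove unconditional lower bounds that address both points on the randomized CRCW \PRAM{}. For $D\le\polylog n$ and $2n\le P\le n^{4/3}$ processors, deciding whether two vertices are within distance $D$ or disconnected takes $\Omega(\min\{D,\ \log D+\log\log_{P/n}n\})$ steps. This matches the better of the two known work-efficient algorithms. With $n\polylog n$ processors, directed reachability and constant-factor approximation of undirected distances take $\Omega(D)$ steps for every $D\le\sqrt{\log n/\log\log n}$. In this range breadth-first search is optimal, and the transitive closure bottleneck is a theorem.

In the connectivity bound, $D$ is the distance between the two vertices and not the diameter. Our bounds do not extend to the \MPC{} model.
\end{abstract}

\section{Introduction}

Deciding whether two vertices are joined by a path is one of the oldest problems in parallel computing, and it has two textbook solutions. If the path has length $D$, breadth-first search (BFS) finds it in $O(D)$ steps with one processor per edge. Repeated squaring of the adjacency matrix needs only $O(\log D)$ steps, but polynomially more processors. For directed graphs this gap is known as the \emph{transitive closure bottleneck}~\cite{KR}. For undirected graphs, Andoni et al.~\cite{ASSWZ} and Behnezhad et al.~\cite{BDELM} closed most of it. The question behind both lines of work is:
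\begin{center}
\emph{How quickly can a path of length $D$ be found without the resources to square the graph?}
\end{center}
We answer it for small $D$ on the CRCW \PRAM{}.

\paragraph{The \PRAM{} model.} There are $P$ processors and a shared memory. Words, addresses and processor states have $O(\log n)$ bits. In one step, each processor reads a cell, changes its state, and may write to a cell. Write conflicts are won by the processor of smallest index, so the \emph{arbitrary} and \emph{common} variants are special cases. State changes are arbitrary functions, which may depend on the processor and on the step. The output is determined by the final state of processor~1.

A randomized algorithm is any distribution over such machines, and must be correct with probability $2/3$ on every valid input. Every algorithm is charged at least one step. The input is read-only and contains both an edge list and adjacency arrays. A graph has \emph{size $n$} if it has at most $n$ vertices and at most $n$ edges. Throughout, $n$ is sufficiently large and logarithms are binary.

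\paragraph{What we know.} Behnezhad et al.~\cite{BDELM} compute the components of an $m$-edge graph of diameter $D$ in $O(\log D+\log\log_{m/n}n)$ rounds of the Massively Parallel Computation (\MPC{}) model, with $O(m)$ total space. Liu, Tarjan and Zhong~\cite{LTZ} obtain the same time on a CRCW \PRAM{} with $O(m)$ processors. Both analyses follow one shortest path between one pair of vertices. They show that two vertices at distance $D$ are brought within constant distance in this time, whatever the diameter is (see also \cite[Section~3.2]{FLS}). These algorithms therefore solve the following problem.
\begin{quote}
\Conn: given an undirected graph and vertices $s,t$ that are either within distance $D$ or in different components, decide which is the case.
\end{quote}
Together with BFS, this gives time $O(\min\{D,\ \log D+\log\log_{P/n}n\})$ on graphs of size $n$ with $P\ge2n$ processors. No comparable speedup is known for directed reachability or for distances.

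\paragraph{Our contribution.} Our main result is that this expression is optimal.

\begin{theorem}[main result]\label{thm:main}
Let $2\le D\le\polylog n$ and $2n\le P\le n^{4/3}$. Every randomized CRCW \PRAM{} with $P$ processors that solves \Conn{} on graphs of size $n$ takes
\[
\Omega\big(\min\{D,\ \log D+\log\log_{P/n}n\}\big)\quad\text{steps.}
\]
\end{theorem}

For example, with $n\polylog n$ processors and $D=\log\log n$, no algorithm improves on BFS by more than a constant factor, although repeated squaring is exponentially faster.

For directed graphs and for distances, BFS remains optimal on much longer paths.

\begin{theorem}\label{thm:reach}
Let $P\ge2n$, and for an integer $\alpha\ge1$ put
\[
H_\alpha=\min\left\{\frac D\alpha,\ \frac{\log_{P/n}n}{\alpha},\ \sqrt{\frac{\log n}{\alpha\log\log n}}\right\}.
\]
On graphs of size $n$, every randomized CRCW \PRAM{} with $P$ processors takes
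\begin{enumerate}
\item[(a)] $\Omega(H_1)$ steps to decide whether $s$ reaches $t$ in an acyclic digraph of depth at most $D$;
\item[(b)] $\Omega(H_1)$ steps to decide whether a digraph is strongly connected, even if each of its strong components has diameter at most $D$;
\item[(c)] $\Omega(H_\alpha)$ steps to output a number in $[\dist(s,t),\ \alpha\dist(s,t)]$ in a connected, undirected, unweighted graph of diameter at most $D$.
\end{enumerate}
\end{theorem}

So on graphs of logarithmic diameter with near-linear work, connected components take $O(\log\log n)$ steps, while constant-factor approximate distances take $\Omega(\sqrt{\log n/\log\log n})$. Part~(b) rules out a directed analogue of the algorithms of \cite{BDELM,LTZ} on this machine.

\paragraph{What is not proved.} The hard graphs for Theorem~\ref{thm:main} may have diameter much larger than $D$. The theorem therefore does not decide whether $O(\log D)$ steps suffice when \emph{every} connected pair is within distance $D$. It shows that such an algorithm would have to use the promise on pairs other than $s,t$, which an analysis along one path does not do. Our proofs also do not cover models with constant-time prefix sums, such as \MPC{} and the multiprefix \PRAM{} of \cite{BDELM}. Unconditional \MPC{} lower bounds face barriers from circuit complexity~\cite{RVW}.

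\paragraph{Comparison with the state-of-the-art.} After work of Ajtai~\cite{Ajtai} and of Beame, Impagliazzo and Pitassi~\cite{BIP}, Rossman~\cite{R14} proved that polynomial-size circuits need depth $\Omega(\log D)$ to detect a path of length $D\le\log\log n$. Chen, Oliveira, Servedio and Tan~\cite{COST} proved $\Omega(\log D/\log\log D)$ for all $D$. In \MPC{}, an $\Omega(\log D)$ bound follows from the \textsc{2-Cycle} conjecture~\cite{BDELM,CC}. All of these allow polynomial resources, so none can exceed the $O(\log D)$ time of repeated squaring. For near-linear work, our $\Omega(D)$ bounds are exponentially larger. To our knowledge, they are the first to separate near-linear from polynomial work for these problems on a general parallel machine.

\subsection{Further Related Work}

Balliu et al.~\cite{BLMOU} remove the $\log\log n$ term in \MPC{} for forests. For directed reachability, see \cite{Fineman,JLS,ABPS} for algorithms with near-linear work, and \cite{KP} for polylogarithmic depth. Polynomial lower bounds are known for methods that add shortcuts~\cite{Hesse,HRZ,BFHHS}, but they do not constrain other algorithms. Undirected distances can be $(1+\epsilon)$-approximated with near-linear work in polylogarithmic depth~\cite{ASZ,Li}. By Theorem~\ref{thm:reach}, a power of $\log n$ is needed for this even at logarithmic diameter. Lower bounds that depend on the number of processors were known for other tasks, including approximate compaction~\cite{Chaudhuri}, load balancing~\cite{MacKenzie} and clique detection~\cite{R08}.

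Several of our tools come from earlier work. Planting a small structure and tracking which of its edges each gate depends on is Rossman's method~\cite{R08,R14}. The low sensitivity of shallow circuits comes from \cite{Hastad,LMN,Boppana}, and step-by-step bounds on dependence in a \PRAM{} go back to \cite{CDR}. Layered permutation graphs are used in \cite{Ajtai,BIP}, and layered graphs of larger degree appear in streaming lower bounds~\cite{GO}. What we add is the collision argument of Sections~\ref{sec:coll} and~\ref{sec:time}, and the reduction of Section~\ref{sec:conn}.

\subsection{Paper Organization}

Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:plant} shows that a planted path is hard to detect. From this, Section~\ref{sec:conn} derives Theorem~\ref{thm:main} and Section~\ref{sec:reach} derives Theorem~\ref{thm:reach}. Appendix~\ref{apx} contains two routine simulations.

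\section{High-Level Overview of Techniques}\label{sec:overview}

\paragraph{A planted path.} Take $k+1$ layers of $q$ vertices, and join consecutive layers by $d$ random perfect matchings. Plant a path from a vertex $s$ in the first layer to a vertex $t$ in the last. If even one edge of the path is left unplanted, the input is uniformly random. An algorithm that detects the path must therefore depend on many of its edges.

\paragraph{Why the number of processors matters.} On a random input, the state of a processor after $T$ steps is sensitive to only $\lambda=(\log q)^{O(T)}$ edges. All processors together thus watch about $P\lambda^2$ pairs of edges. There are $qd^2$ pairs of consecutive edges around each layer. If $P$ is close to the input size and $d$ is much larger than $\lambda^2$, almost none of these pairs are watched. This count fails near $s$ and $t$, where the algorithm knows where to look. We show that the region where it fails grows by only $O(1)$ layers per step.

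\subsection{Our Lower Bound: The Roadmap}

We run the algorithm on all $2^k$ inputs obtained by planting a subset of the path. Call a missing edge \emph{interior} if other edges are missing on both sides of it. An interior edge is uniformly random even after the input is revealed. This gives two properties, stated formally in Lemma~\ref{lem:good}.

\medskip\noindent\textbf{Property 1.} Planting an interior edge changes only a few processor states.

\medskip\noindent\textbf{Property 2.} A processor changed by one interior edge never accesses a cell whose first few writers are changed by another.

\medskip
We then maintain a middle segment of the path, keep all edges outside it planted, and show that every state depends on at most one edge of the segment. The difficulty lies in concurrent writes. An edge at the boundary of the segment may switch many writers on or off, and so decide which of the others matter. We handle this by shortening the segment twice per step. After the first shortening, Property~1 leaves few writers that vary, so only the first few writers of a cell can win. After the second, Property~2 applies. For $d=1$, the same argument shows that the stretch of path on which a state depends grows by at most a constant factor per step.

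\paragraph{Hiding the components.} An undirected graph without the planted path still contains long paths from $s$ to $t$. For Theorem~\ref{thm:main} we take two copies of the graph, scramble them, and ask whether $s$ and $t$ lie in the same copy. A fast algorithm cannot notice the planted path, so it must answer well even without it. We show that it could then follow paths of length about $\log_d q$ in an instance with $d=1$. That takes $\Omega(\log\log_d q)$ steps.

\section{Main Lower Bound: Detecting a Planted Path}\label{sec:plant}

\subsection{The Instances}

A \emph{layered instance} of width $q$, degree $d$ and length $k$ is a triple $x=(\pi,s,t)$. Here $s,t\in[q]$, and $\pi$ consists of permutations $\pi_{i,a}$ of $[q]$ for $i\in[k]$ and $a\in[d]$. The instance is stored in $2kdq+2$ words, holding $s$, $t$, and the tables of all $\pi_{i,a}$ and $\pi_{i,a}^{-1}$.

The graph $G(x)$ has layers $V_0,\dots,V_k$, each a copy of $[q]$. It has an edge with label $a$ from $u\in V_{i-1}$ to $\pi_{i,a}(u)\in V_i$. We view $s$ as a vertex of $V_0$ and $t$ as a vertex of $V_k$.

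Let $\Unif$ be the uniform distribution on instances. In the distribution $\Plant$, both $\pi$ and $s$ are uniform, and $t$ is reached from $s$ by following $k$ uniformly random labels. The \emph{advantage} of an algorithm is the absolute difference between its acceptance probabilities on $\Plant$ and $\Unif$.

\begin{lemma}\label{lem:main}
There is an absolute integer constant $C\ge1004$ such that the following holds for words of $O(\log q)$ bits and sufficiently large $q$. Let $d\le q$, $P\le q^2$ and $T\ge1$, and put
\[
\Lambda=2^{Ck}(\log q)^{CT}\max\{1,\ P/(dq)\}^2 .
\]
Suppose that
\[
\text{(i) } k\ge CT \text{ and } \Lambda\le d,\qquad\text{or}\qquad\text{(ii) } k\ge C4^T\text{ and }\Lambda\le q.
\]
Then every randomized algorithm with $P$ processors and $T$ steps has advantage at most $1/100$.
\end{lemma}

The rest of this section proves the lemma. By averaging, we may fix a deterministic algorithm. In both cases $2^{Ck}\le q$.

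A \emph{switch} in layer $i$ is a tuple $e=(i,u,a,v)$ with $u,v\in[q]$ and $a\in[d]$. Each layer has $dq^2$ switches. The instance $x^e$ is obtained from $x$ by exchanging the values $\pi_{i,a}(u)$ and $v$ in $\pi_{i,a}$, so that $u$ is now mapped to $v$.

Choose $\pi$, vertices $v_0,\dots,v_k\in[q]$ and labels $a_1,\dots,a_k\in[d]$ uniformly and independently. Put $e_i=(i,v_{i-1},a_i,v_i)$. For $S\subseteq[k]$, let $x_S$ be the result of applying the switches $e_i$ with $i\in S$ to $(\pi,v_0,v_k)$. They act on different layers, so their order is irrelevant.

An index $i\notin S$ is \emph{interior} for $S$ if $[k]\setminus S$ contains both a smaller and a larger index. Two interior indices are \emph{separated} if some index strictly between them lies outside $S$.

\begin{lemma}\label{lem:fresh}
We have $x_{[k]}\sim\Plant$, and $x_S\sim\Unif$ for every $S\ne[k]$. Conditioned on $x_S$:
\begin{enumerate}
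\item if $i$ is interior, then $e_i$ is a uniform switch in layer $i$;
\item if $i\ne j$ are interior, each value of $(e_i,e_j)$ has probability at most $1/(d^2q^3)$, and at most $1/(d^2q^4)$ if they are separated.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying $e_i$ is a $q$-to-one map from all permutations onto those that send $v_{i-1}$ to $v_i$. So the permutations of $x_S$, the vertices and the labels are jointly uniform, subject to $e_i$ being an edge for each $i\in S$.

We can sample this distribution in another order. Choose the permutations of $x_S$ and the labels uniformly. Choose $v_0$, and each $v_i$ with $i\notin S$, uniformly. For $i\in S$, obtain $v_i$ from $v_{i-1}$ by following label $a_i$. For $S=[k]$ this is the definition of $\Plant$.

Otherwise $v_0,\dots,v_k$ splits into at least two \emph{runs}, a new one starting at each $i\notin S$. Given the permutations and labels, the runs are independent and each $v_i$ is uniform. Hence $x_S$ is uniform and independent of the labels, and conditioning on it affects only the first and last runs.

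Call the other runs \emph{inner}. If $i$ is interior, $v_{i-1}$ and $v_i$ lie in different inner runs. If $i<j$ are interior, $v_{i-1},v_i,v_j$ lie in three different inner runs. If they are also separated, $v_{j-1}$ lies in a fourth.
\end{proof}

\subsection{Analysis -- Sensitivity}

We describe a computation by \emph{snapshots}. There is one snapshot for each processor and each time $0,\dots,T$. There is also one for each input word, at time $0$. For a snapshot $z$, let $z(x)$ be the corresponding processor state or input word on input $x$. This value determines the write that $z$ performs, if any, and the address that it reads in the next step. We regard an input snapshot as writing its word to its own cell. The number of snapshots is $W=P(T+1)+2kdq+2$.

Order the snapshots by decreasing time, and within each time by priority. Let $\Z_\tau$ be the set of snapshots of time at most $\tau$. A read of cell $c$ in step $\tau+1$ returns the value written by the \emph{first} snapshot of $\Z_\tau$ that writes to $c$, or $0$ if there is none.

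A \emph{test} is a Boolean function of $x$ of one of two kinds:
\begin{itemize}
\item ``$z(x)=\sigma$'', for a snapshot $z$ and a value $\sigma$;
\item ``some snapshot in $I$ writes to $c$'', for an interval $I$ of the order and an address $c$.
\end{itemize}
There are $q^{O(1)}$ tests. Each has an AND/OR/NOT circuit of size $q^{O(1)}$ and depth $O(T)$ (Appendix~\ref{apx}). We use the switching lemma in its decision-tree form.

\begin{fact}[H\aa stad~\cite{Hastad}; see {\cite[Section~4.4]{OD}}]\label{fact:switch}
There is an absolute constant $c_0\ge1$ with the following property. Take a DNF or CNF of width at most $h$. Independently leave each variable free with probability $p$, and otherwise fix it to a uniform bit. The restricted function has decision-tree depth at least $h$ with probability at most $(c_0ph)^h$.
\end{fact}

\begin{lemma}\label{lem:calm}
There is $\lambda=(\log q)^{O(T)}$ such that, with probability at least $1-1/q$ over $x\sim\Unif$, every test $f$ satisfies $f(x^e)\ne f(x)$ for at most $\lambda q$ switches $e$.
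\end{lemma}
We call such an instance \emph{calm}.
\begin{proof}
First consider a function $\varphi$ on a Boolean cube with a circuit of size $q^{O(1)}$ and depth $\Delta=O(T)$. Let $h=\lceil C_1\log q\rceil$ for a large constant $C_1$, and let $p=1/(2c_0h)$. A gate whose inputs have decision trees of depth at most $h$ is a DNF or CNF of width at most $h$. Apply Fact~\ref{fact:switch} once per layer. Under a restriction with parameter $p^\Delta$, the function $\varphi$ then has decision-tree depth at most $h$, except with probability $q^{O(1)}2^{-h}$.

This restriction can be generated by choosing a uniform point $y$ and then freeing each coordinate with probability $p^\Delta$. Suppose $\varphi$ is sensitive to at least $\lambda_0=8hp^{-\Delta}$ coordinates at $y$. By Chebyshev's inequality, more than $h$ of them are freed with probability at least $1/2$, and then the decision-tree depth exceeds $h$. Therefore
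\begin{equation}\label{eq:tail}
\Pr_y[\varphi\text{ has at least }\lambda_0\text{ sensitive coordinates at }y]\le\delta:=q^{O(1)}2^{-h}.
\end{equation}

Now fix a test $f$. A \emph{swap} exchanges two given values in one given permutation $\pi_{i,a}$. Let $N(x)$ be the number of swaps that change $f(x)$. For each $(i,a)$, choose a uniform maximum matching of $[q]$, and let $\mathcal M$ be the resulting set of swaps. Each swap belongs to $\mathcal M$ with probability at least $1/q$. Let $Y$ be the number of swaps in $\mathcal M$ that change $f(x)$, where $x$ is uniform and independent of $\mathcal M$.

The swaps in $\mathcal M$ commute. We may generate $x$ by applying a uniform subset $y\in\{0,1\}^{\mathcal M}$ of them to a uniform instance $x_0$. For fixed $x_0$ and $\mathcal M$, each word of $x$ depends on at most one bit of $y$. So \eqref{eq:tail} gives $\Pr[Y\ge\lambda_0]\le\delta$.

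If $N(x)>2\lambda_0q$, then $\mathbb E[Y\mid x]>2\lambda_0$. As $Y\le kdq$, this implies $\Pr[Y\ge\lambda_0\mid x]\ge1/(kdq)$. Hence $\Pr[N(x)>2\lambda_0q]\le kdq\,\delta$. For large $C_1$, the sum of these bounds over all tests is at most $1/q$. Every switch that changes $x$ performs a swap, and each swap is performed by exactly two switches. So $\lambda=4\lambda_0$ works.
\end{proof}

\subsection{Analysis -- Collisions}\label{sec:coll}

Put $B=W/(dq)$ and $r=\lceil1000\,k2^kB\lambda\rceil$. We need three definitions.
\begin{itemize}
\item A snapshot $z$ is \emph{affected} if $z(x_S)\ne z(x_{S\cup\{i\}})$ for some $S$ and some $i$ that is interior for $S$.
\item A switch $e$ \emph{disturbs} $(c,\tau)$ at $x$ if some $z\in\Z_\tau$ has the following three properties. First, $z(x^e)\ne z(x)$. Second, $z$ writes to $c$ on $x$ or on $x^e$. Third, at most $r$ snapshots of $\Z_\tau$ that precede $z$ write to $c$ on $x$.
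\item An ordered pair of switches $(e,e')$ \emph{collides} at $x$ if some snapshot $u$ with $u(x^e)\ne u(x)$ reads or writes an address $c$, on $x$ or on $x^e$, such that $e'$ disturbs $(c,\tau)$ at $x$ for some $\tau<T$.
\end{itemize}

\begin{claim}\label{cl:count}
At a calm instance $x$, at most $16TrW\lambda^2q^2$ ordered pairs collide.
\end{claim}
\begin{proof}
Fix $(c,\tau)$. The snapshots of $\Z_\tau$ that write to $c$ on $x$ cut the rest of $\Z_\tau$ into intervals, possibly empty. A snapshot $z$ that witnesses a disturbance is one of the first $r+1$ writers, or lies in one of the first $r+1$ intervals. In the former case the switch flips the test that $z$ has its present value. In the latter case $z$ starts writing to $c$, so the switch flips the test for that interval and $c$. Hence at most $(2r+2)\lambda q\le4r\lambda q$ switches disturb $(c,\tau)$.

A colliding pair is now specified by one of $W$ snapshots $u$, one of at most $\lambda q$ switches $e$ that change $u$, one of at most four addresses, one of $T$ times, and one of at most $4r\lambda q$ switches $e'$.
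\end{proof}

\begin{lemma}\label{lem:good}
With probability at least $0.997$, both of the following hold.
\begin{enumerate}
\item[(P1)] At most $r$ snapshots are affected.
\item[(P2)] In case~(i), $(e_i,e_j)$ does not collide at $x_S$ for any $S$ and any distinct interior $i,j$. In case~(ii), the same holds for all separated interior $i,j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:fresh} and~\ref{lem:calm}, all $x_S$ with $S\ne[k]$ are calm, except with probability $2^k/q\le0.001$.

Fix $S$ and an interior $i$, and condition on a calm value of $x_S$. By Lemma~\ref{lem:fresh}, the switch $e_i$ changes a given snapshot with probability at most $\lambda q/(dq^2)$. It thus changes at most $B\lambda$ snapshots in expectation. Sum over $S$ and $i$ and apply Markov's inequality. The probability that the instances are calm and (P1) fails is at most $0.001$.

Next fix $S$ and interior $i\ne j$, and again condition on a calm value of $x_S$. By Lemma~\ref{lem:fresh} and Claim~\ref{cl:count}, the pair $(e_i,e_j)$ collides with probability at most $16TrB\lambda^2/d$. If $i,j$ are separated, the bound is smaller by a factor $q$. There are at most $k^22^k$ choices of $(S,i,j)$. Since $B\le(T+1)P/(dq)+4k$, for large enough $C$ we have
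\[
k^22^k\cdot16TrB\lambda^2\le\Lambda/1000 .
\]
In either case, the probability that the instances are calm and (P2) fails is at most $0.001$.
\end{proof}

\subsection{Analysis -- Running Time}\label{sec:time}

Fix an outcome that satisfies (P1) and (P2). For an interval $M\subseteq[k]$, the \emph{$M$-cube} is the family of sets $S$ with $[k]\setminus M\subseteq S\subseteq[k]$. Let $\dep_M(z)\subseteq M$ be the set of coordinates on which $S\mapsto z(x_S)$ depends within this cube. On the $M$-cube, $z(x_S)$ is determined by $S\cap\dep_M(z)$. If $M'\subseteq M$, then $\dep_{M'}(z)\subseteq\dep_M(z)$. The \emph{span} of a set of indices is the size of the smallest interval containing it.

Let $\ell_\tau=1$ in case~(i) and $\ell_\tau=4^\tau$ in case~(ii). Let $M_0=[k]$, and obtain $M_{\tau+1}$ from $M_\tau$ by removing $2\ell_\tau$ indices at each end. In both cases $|M_T|\ge1000\,\ell_T$.

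\begin{lemma}\label{lem:span}
For all $\tau\le T$ and $z\in\Z_\tau$, the set $\dep_{M_\tau}(z)$ has span at most $\ell_\tau$.
\end{lemma}
\begin{proof}
We use induction on $\tau$. Initial states are constant and an input word depends on at most one switch, so the statement holds for $\tau=0$.

Assume it for some $\tau<T$. Write $\ell=\ell_\tau$, $M=M_\tau$ and $M'=M_{\tau+1}$. Let $M^\circ$ be $M$ with $\ell$ indices removed at each end, so that $M'\subset M^\circ\subset M$. For $z\in\Z_\tau$ put $A_z=\dep_{M^\circ}(z)$. This set has span at most $\ell$.

\begin{claim}\label{cl:few}
At most $r$ snapshots of $\Z_\tau$ are nonconstant on the $M^\circ$-cube.
\end{claim}
\begin{proof}
For such a snapshot $z$, take $S$ in the $M^\circ$-cube and $i\in M^\circ\setminus S$ with $z(x_S)\ne z(x_{S\cup\{i\}})$. The set $\dep_M(z)$ contains $i$ and has span at most $\ell$, so it contains neither endpoint of $M$. Deleting both endpoints from $S$ leaves the two values of $z$ unchanged and makes $i$ interior. So $z$ is affected, and (P1) applies.
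\end{proof}

Call a snapshot of $\Z_\tau$ \emph{live} if it is nonconstant on the $M'$-cube. A live snapshot $u$ \emph{meets} a live snapshot $z$ if there is an address $c$ such that
\begin{itemize}
\item $u$ reads or writes $c$ at some point of the $M'$-cube, and
\item $z$ is the first writer to $c$ in $\Z_\tau$ at some, possibly different, point of the $M'$-cube.
\end{itemize}
Let $\ell^*=1$ in case~(i) and $\ell^*=2\ell$ in case~(ii).

\begin{claim}\label{cl:meet}
If $u$ meets $z$, then $A_u\cup A_z$ has span at most $\ell^*$.
\end{claim}
\begin{proof}
Suppose not. Then $A_u$ and $A_z$ are disjoint. In case~(ii), there is also an index with all of $A_u$ strictly on one side of it and all of $A_z$ strictly on the other.

Start at a point of the $M'$-cube where $u$ accesses $c$, and walk in the cube until the value of $u$ first changes. This gives $S_u$ in the $M'$-cube and $i\in M'\setminus S_u$ such that $u(x_{S_u})\ne u(x_{S_u\cup\{i\}})$, and one of these two values accesses $c$. In the same way we get $S_z$ and $j$ for $z$, where one of the two values writes to $c$. Note that $i\in A_u$ and $j\in A_z$. Define
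\[
S=([k]\setminus M^\circ)\ \cup\ (S_u\cap A_u)\ \cup\ (S_z\cap A_z).
\]
This set agrees with $S_u$ on $A_u$ and with $S_z$ on $A_z$. So applying $e_i$ to $x_S$ changes $u$ exactly as above, and applying $e_j$ to $x_S$ changes $z$ exactly as above.

Each of $A_u$ and $A_z$ intersects $M'$ and has span at most $\ell$, so neither contains an endpoint of $M^\circ$. These endpoints are therefore outside $S$, and $i,j$ are interior for $S$. In case~(ii) they are also separated.

Finally, consider a snapshot of $\Z_\tau$ that precedes $z$ and writes to $c$ on $x_S$. It does not write to $c$ at the point where $z$ is the first writer, so it is nonconstant on the $M^\circ$-cube. By Claim~\ref{cl:few} there are at most $r$ such snapshots. Thus $e_j$ disturbs $(c,\tau)$ at $x_S$, and $(e_i,e_j)$ collides at $x_S$. This contradicts (P2).
\end{proof}

The snapshots of $\Z_\tau$ satisfy the statement for $\tau+1$ because $M'\subseteq M$. Let $u^+$ be a snapshot of time $\tau+1$, and let $u$ be the previous snapshot of the same processor. Consider all addresses that $u$ reads on the $M'$-cube. Let $F$ be the set of snapshots that are the first writer in $\Z_\tau$ to one of these addresses at some point of that cube. On the $M'$-cube, the value of $u^+$ is a function of the values of the snapshots in $F\cup\{u\}$. Hence $\dep_{M'}(u^+)$ is contained in the union of the sets $A_z$ over the live $z\in F\cup\{u\}$.

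If none of them is live, we are done. If $u$ is live, it meets every live member of $F$. Otherwise $u$ reads a single address, and any live member of $F$ meets all the others. In both cases one live snapshot $u^*$ meets all the other live ones. By Claim~\ref{cl:meet}, the union lies within distance $\ell^*-1$ of a fixed element of $A_{u^*}$. Its span is at most $2\ell^*-1\le\ell_{\tau+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Choose $j\in M_T$ uniformly and independently of everything else. Suppose (P1) and (P2) hold. By Lemma~\ref{lem:span}, the output depends on at most $\ell_T\le|M_T|/1000$ coordinates of the $M_T$-cube. By Lemma~\ref{lem:good}, the outputs on $x_{[k]}$ and $x_{[k]\setminus\{j\}}$ therefore differ with probability at most $0.004$. By Lemma~\ref{lem:fresh}, these two instances have distributions $\Plant$ and $\Unif$.
\end{proof}

\section{From Planted Paths to Connectivity}\label{sec:conn}

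In this section $G(x)$ is undirected. Write $K=P/n\ge2$, and let $\varepsilon>0$ be a constant that is sufficiently small in terms of $C$.

\begin{lemma}\label{lem:loglog}
For every $D$, solving \Conn{} on graphs of size $n$ with $Kn$ processors takes $\Omega(\min\{D,\ \log\log_Kn\})$ steps.
\end{lemma}

We first derive the main theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given Lemma~\ref{lem:loglog}, it remains to prove a bound of $\Omega(\log D)$. Since $D\le\polylog n$, we may assume $D\le\log n$. Suppose an algorithm takes $T\le\varepsilon\log D$ steps.

Let $d=1$, $k=C4^T$ and $q=\lfloor n/(k+1)\rfloor$. Then $k\le(4C)^T\le\sqrt D$ and $\Lambda\le n^{2/3+o(1)}\le q$. The graph $G(x)$ consists of $q$ disjoint paths of length $k$, so it satisfies the promise. Its terminals are connected with probability $1$ under $\Plant$ and $1/q$ under $\Unif$. The algorithm has advantage at least $1/3-1/q$, contradicting case~(ii) of Lemma~\ref{lem:main}.
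\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loglog}]
Let $L=\log_Kn$. Let the algorithm take $T-2$ steps, and suppose for contradiction that $T\le\varepsilon\min\{D,\log L\}$. In particular $L\ge2^{1/\varepsilon}$. Set
\[
k=CT,\quad d=\lceil K^2(\log n)^{2CT}\rceil,\quad q=\Big\lfloor\frac n{4kd}\Big\rfloor,\quad R=C4^T,\quad N=(2d)^{R+1}.
\]
Then $k\le D$ and $R+1\le(8C)^T\le L^{1/4}\le(\log n)^{1/4}$. Consequently
\[
\log N\le L^{1/4}\,(4\log K+2CT\log\log n)\le4L^{-3/4}\log n+o(\log n)\le\frac{\log n}{100}.
\]
So $K\le d\le N\le n^{0.01}$ and $q\ge n^{0.98}$. Also $P/(dq)\le8kK$, which gives
\[
\Lambda\le2^{C^2T}(\log n)^{CT}(8kK)^2\le d .
\]
Case~(i) of Lemma~\ref{lem:main} thus applies to instances with parameters $(q,d,k)$.

\paragraph{Two scrambled copies.} Let $V$ be the vertex set of $G(x)$, and let $g:V\to\{0,1\}$. Give each edge $uv$ the \emph{sign} $g(u)\oplus g(v)$. Define a graph $G(x,g)$ on $V\times\{0,1\}$ by joining $(u,b)$ to $(v,\,b\oplus g(u)\oplus g(v))$ for each edge $uv$ and each bit $b$. Its terminals are $(s,0)$ and $(t,0)$. This graph has size $n$ and depends on $g$ only through the signs.

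The bit $b\oplus g(v)$ is constant along edges, so $G(x,g)$ consists of two disjoint copies of $G(x)$. For $x$ in the support of $\Plant$, the terminals are at distance $k$ if $g(s)=g(t)$, and are disconnected otherwise.

Say that an algorithm \emph{succeeds} on $(x,g)$ if it outputs $g(s)\oplus g(t)$ on $G(x,g)$. By fixing the random choices of the assumed algorithm, we get a deterministic algorithm $\mathcal A$ that succeeds with probability at least $2/3$ for $x\sim\Plant$ and uniform $g$. We run $\mathcal A$ for $T-2$ steps even on inputs that violate the promise.

\begin{claim}\label{cl:unif}
For $x\sim\Unif$ and uniform $g$, the algorithm $\mathcal A$ succeeds with probability at least $0.65$.
\end{claim}
\begin{proof}
Consider the following randomized algorithm on input $x$. It draws $g$, simulates $\mathcal A$ on $G(x,g)$, reads $s$ and $t$, and accepts if $\mathcal A$ succeeded. This takes $T$ steps (Appendix~\ref{apx}). Its advantage is at most $1/100$ by Lemma~\ref{lem:main}.
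\end{proof}

\paragraph{Many disjoint trees.} A \emph{renaming} $\gamma$ permutes the vertices within each layer, and acts on instances accordingly. Let $p(x)$ be the probability that $\mathcal A$ succeeds on $(\gamma x,g)$, for uniform $\gamma$ and $g$. The function $p$ is invariant under renamings. Its mean under $\Unif$ is at least $0.65$, so $p(x)\ge0.6$ with probability at least $1/8$.

A \emph{move} is a label together with a direction, forward or backward. A \emph{route} is a sequence of at most $R$ moves that starts in layer $0$, stays within layers $0,\dots,k$, and never immediately undoes a move. There are at most $N$ routes. Call $s$ \emph{tree-like} if distinct routes from $s$ end at distinct vertices.

Expose the edges of the routes from $s$ in BFS order. Until a vertex is repeated, each new edge ends at a uniform choice among at least $q-N$ vertices. So $s$ is tree-like except with probability at most $N^2/(q-N)=o(1)$.

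We can therefore fix $\pi$ and $t$ such that at least $q/10$ vertices $s\in V_0$ are tree-like and have $p(\pi,s,t)\ge0.6$. Greedily select such vertices at pairwise distance more than $2R$. Each selection excludes at most $N^2$ vertices. At most one selected vertex is within distance $R$ of $t$, and we discard it. This leaves sources $s_1,\dots,s_{q'}$ with $q'\ge n^{0.95}$.

Write $[j,\omega]$ for the endpoint of route $\omega$ from $s_j$. These vertices are all distinct, and none is $t$. A \emph{tree edge} is an edge traversed by one of these routes. Every edge at a vertex $[j,\omega]$ with $|\omega|<R$ is a tree edge.

\paragraph{Embedding long paths.} Let $y=(\sigma_1,\dots,\sigma_R,\,j_0,\,j_1)$ be a layered instance of width $q'$, degree $1$ and length $R$, with terminals $j_0$ and $j_1$. Put $\phi_i=\sigma_R\circ\dots\circ\sigma_{i+1}$, with $\phi_R$ the identity. Under $\Plant$ we have $j_1=\phi_0(j_0)$. Under $\Unif$, the terminal $j_1$ is uniform and independent of the rest.

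Define $\pi'$ by rewiring the tree edges of $\pi$. Whenever a route $\omega'$ of length $i$ extends $\omega$ by one move, that move now leads from $[j,\omega]$ to $[\sigma_i(j),\omega']$. All other edges are kept. Let $x'=(\pi',s_{j_0},t)$.

\begin{claim}\label{cl:iso}
For every $y$, we have $p(x')\ge0.6$.
\end{claim}
\begin{proof}
Map $[j,\omega]$ to $[\phi_{|\omega|}(j),\omega]$ and fix all other vertices. This is a renaming, because the layer of $[j,\omega]$ depends only on $\omega$. Since $\phi_{i-1}=\phi_i\circ\sigma_i$, it takes the rewired edges to the original tree edges, preserving labels. It fixes both ends of every other edge. So it takes $x'$ to $(\pi,s_{\phi_0(j_0)},t)$.
\end{proof}

Choose a uniform function $g_0:V\to\{0,1\}$ and uniform bits $\kappa_1,\dots,\kappa_{q'}$. Define
\[
g([j,\omega])=g_0([j,\omega])\oplus\kappa_{\phi_{|\omega|}(j)},\qquad g(v)=g_0(v)\ \text{ for all other }v .
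\]
For fixed $y$ and $\kappa$, the function $g$ is uniform. Its values involve long compositions, but its signs on $G(x')$ do not. On a rewired edge the two $\kappa$ terms are equal and cancel. An endpoint of any other edge is either outside the trees, or is some $[j,\omega]$ with $|\omega|=R$, whose $\kappa$ term is $\kappa_j$. Hence, given $g_0$ and $\kappa$, each word of $G(x',g)$ is determined by at most one word of $y$.

Now consider the following randomized algorithm on input $y$.
\begin{enumerate}
\item Draw $g_0$, $\kappa$ and a uniform renaming $\gamma$.
\item Simulate $\mathcal A$ on $G(\gamma x',\,g\circ\gamma^{-1})$.
\item Read $j_0$ and $j_1$. Accept if the output of $\mathcal A$ equals $g_0(s_{j_0})\oplus\kappa_{j_1}\oplus g_0(t)$.
\end{enumerate}
It uses $P$ processors and $T$ steps.

Under $\Plant$, the bit in step~3 equals $g(s_{j_0})\oplus g(t)$. The algorithm then accepts with probability at least $0.6$, by Claim~\ref{cl:iso}. Under $\Unif$, condition on everything except $j_1$. The simulation does not depend on $j_1$, so the acceptance probability is at most the frequency of the more common value in $\kappa$. This frequency has expectation $1/2+O(1/\sqrt{q'})$. The advantage is therefore at least $0.1-o(1)$.

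For the parameters $(q',1,R)$ we have $R=C4^T$, $P\le q'^2$ and
\[
\Lambda\le2^{CR}(\log n)^{CT}(P/q')^2\le n^{0.12+o(1)}\le q' .
\]
This contradicts case~(ii) of Lemma~\ref{lem:main}.
\end{proof}

\section{Reachability and Distances}\label{sec:reach}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
Take $\alpha=1$ for parts (a) and (b). Let $K=P/n$, and suppose an algorithm takes $T\le\varepsilon H_\alpha$ steps for a small constant $\varepsilon>0$. Since $T\ge1$, we have $\alpha\le\log n$. Set
\[
k=CT,\qquad d=\lceil K^2(\log n)^{2CT}\rceil,\qquad q=\Big\lfloor\frac n{20\alpha kd}\Big\rfloor .
\]
For small $\varepsilon$ we have $4\alpha k\le D$ and
\[
(\alpha k+1)\log(2d)=O\big(\alpha T\log K+\alpha T^2\log\log n\big)\le\frac{\log n}{10}.
\]
Hence $q\ge n^{0.8}$, $d\le q$ and $P\le q^2$. Moreover $\Lambda\le2^{C^2T}(\log n)^{CT}(40\alpha kK)^2\le d$. So case~(i) of Lemma~\ref{lem:main} applies.

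Under $\Plant$ there is a directed path of length $k$ from $s$ to $t$. Ignoring directions, at most $(2d)^{\alpha k+1}\le n^{0.1}$ vertices lie within distance $\alpha k$ of $s$. So under $\Unif$, with probability $1-o(1)$, the undirected distance from $s$ to $t$ exceeds $\alpha k$, and in particular $s$ does not reach $t$. For each part we give a valid input of size $n$ whose answer distinguishes these two situations. The algorithm then has advantage at least $1/3-o(1)$, a contradiction.

\smallskip\noindent(a) Use the digraph $G(x)$.

\smallskip\noindent(b) Add a layer at each end, matched to its neighboring layer by the transpositions $(1\ s)$ and $(1\ t)$ respectively. Let $s^*$ and $t^*$ be the vertices named $1$ in the two new layers. Add an edge from every other vertex to $s^*$, and from $t^*$ to every other vertex. If $s$ reaches $t$ in $G(x)$, the result is strongly connected with diameter at most $k+4$. Otherwise it has exactly two nontrivial strong components: the descendants of $s^*$ and the ancestors of $t^*$ in the layered graph. Each has diameter at most $k+3$.

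\smallskip\noindent(c) Ignore directions, and join a new vertex to each vertex of $V_0$ by its own path of length $\alpha k$. The result is connected and has diameter at most $4\alpha k$. An $s$--$t$ path through the new vertex is longer than $\alpha k$. A correct estimate is therefore at most $\alpha k$ in the first situation, and larger than $\alpha k$ in the second.
\end{proof}

\appendix
\section{Implementation Details}\label{apx}

\paragraph{Circuits for the tests.} This is the standard simulation of a \PRAM{} by circuits~\cite{SV}. For an input snapshot, the test ``$z(x)=\sigma$'' is an AND of literals. Suppose we have gates for all such tests with $z\in\Z_\tau$. The event that $z$ writes to $c$, with or without a specified value, is an OR of these gates. Cell $c$ holds a value $v$ if some $z\in\Z_\tau$ writes $v$ to it and no preceding snapshot of $\Z_\tau$ writes to it, or if $v=0$ and none writes to it. A processor has state $\sigma$ at time $\tau+1$ if its previous state and the value it reads form one of the pairs that lead to $\sigma$. Each step thus adds $O(1)$ layers and $q^{O(1)}$ gates. A test of the second kind needs one more OR gate.

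\paragraph{Simulating the input.} In each reduction, the vertex set and all degrees are fixed in advance. Each position of the edge list or of an adjacency array therefore has a fixed meaning, such as ``the vertex reached from $u$ by a given move.'' Once the random choices of the reduction are fixed, the content of that position is determined by at most one word of the layered instance. The same holds for the names of the terminals. A processor that would read such a position reads that word instead, and translates it as part of its state change. The reductions thus need no additional steps or processors.

Our graphs may have parallel edges. Subdividing each edge twice makes them simple, and changes $n$ and $D$ by constant factors.

\end{document}
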